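\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setenumerate{label={\normalfont(\textit{\roman*})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator*{\PP}{\mathbb{P}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
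\renewcommand{\subset}{\subseteq}

\begin{document}

\title[The M\"obius functions of $\ZZ$ and $\FF_2{[t]}$]{Orthogonality of the M\"obius functions\\ of $\ZZ$ and $\FF_2[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The binary digits of an integer are the coefficients of a polynomial over $\FF_2$. We show that the M\"obius function of the integer is asymptotically orthogonal to the M\"obius function of the polynomial. More generally, we prove M\"obius orthogonality for all bounded-depth circuits which may use parity gates and gates inverting one polynomial modulo another.
\end{abstract}

\maketitle

\section{Introduction}

It is widely believed that the M\"obius function $\mu$ cannot be predicted by simple means. A bounded sequence $F$ which is easy to produce ought to satisfy
\begin{equation}\label{eq:orth}
\EE_{n\le N}\mu(n)F(n)\to0\quad\text{as }N\to\infty .
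\end{equation}
Sarnak \cite{Sar} conjectured this for sequences of zero entropy. He also asked whether it holds when ``easy'' is understood in the computational sense. Kalai, Kumar and Volk state the affirmative answer as a conjecture.

\begin{conjecture}[{\cite[Section 1.2]{KKV}}]\label{conj}
If $F(n)\in\{-1,1\}$ can be computed from the binary digits of $n$ in polynomial time, then \eqref{eq:orth} holds.
\end{conjecture}

The conjecture implies that factoring is hard, so one studies particular sequences and restricted models of computation. It is known for the Thue--Morse and Rudin--Shapiro sequences \cite{MR10,MR15}, for automatic sequences \cite{Mul} and for semimultiplicative sequences \cite{Kon}. Green \cite{Gre} proved it for bounded-depth circuits, and Bourgain for Walsh functions \cite{Bou1} and monotone functions \cite{Bou2}. In \cite{KKV} it is verified for algebraic circuits with few multiplication gates and for the determinant. That paper also asks for a computational model rich enough to contain natural examples from number theory.

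We are interested in the polynomial-time sequence which most resembles $\mu$ itself. For $n=\sum_i n_i2^i$ with $n_i\in\{0,1\}$, put $f_n=\sum_i n_it^i\in\FF_2[t]$. Let $\mu_2(n)=(-1)^\omega$ if $f_n$ is a product of $\omega$ distinct irreducible polynomials, and $\mu_2(n)=0$ otherwise. Thus $\mu_2$ is what becomes of $\mu$ when carries are dropped from multiplication. Berlekamp's algorithm computes it in polynomial time, so Conjecture \ref{conj} predicts that it is orthogonal to $\mu$. The arguments of \cite{Gre,Bou1,Bou2,KKV} need $F$ to be well approximated by relatively few Walsh functions, or by those of low order. In contrast, every Walsh coefficient of $\mu_2$ is exponentially small in the number of digits \cite{BL}. We are not aware of any earlier cancellation in the following sum.

\begin{alphatheorem}\label{thm:A}
We have $\displaystyle\EE_{n\le N}\mu(n)\mu_2(n)\to0$ as $N\to\infty$.
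\end{alphatheorem}

We obtain this from a result on circuits. Let $f\in\FF_2[t]$ be monic of degree $s\ge1$ and let $\deg g<s$. Write $f=f_0f_1$, where $f_1$ is the largest divisor of $f$ coprime to $g$. An \emph{inversion gate} receives the coefficients of $f$ and $g$, and returns those of the unique $h$ with
\[
\deg h<s,\qquad gh\equiv1\pmod{f_1},\qquad h\equiv0\pmod{f_0}.
\]
In particular, $h=g^{-1}\bmod f$ when $f$ and $g$ are coprime. A \emph{circuit} is built from constants, NOT gates, and AND, XOR and inversion gates of unbounded fan-in. Its size is the number of wires.

\begin{alphatheorem}\label{thm:B}
Let $L=\lceil\log_2N\rceil$. Suppose that $F_N(n)\in\{0,1\}$ is computed from the lowest $L$ binary digits of $n$ by a circuit of depth $O(1)$ and size $\exp(L^{o(1)})$. Then
\[
\EE_{n\le N}\mu(n)F_N(n)\to0\quad\text{as }N\to\infty .
\]
\end{alphatheorem}

Theorem \ref{thm:B} also covers products $\mu_2(n+h_1)\cdots\mu_2(n+h_r)$, and the phases $(-1)^{\operatorname{Tr}(1/x)}$ where $x\in\FF_{2^L}$ has the digits of $n$ as coordinates. Without inversion gates, it gives the case $p=2$ of the conjectures in \cite[Section 1.2]{KKV} on $\mathsf{AC}^0(p)$ and on polynomials of polylogarithmic degree. We see no way to derive Theorem \ref{thm:A} from that special case, because we do not know whether $\mu_2$ is close to a polynomial of low degree. For the same reason we cannot use correlation bounds for polynomials, such as those of \cite{CHL}.

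Our results have limitations. We give no rate of decay, we say nothing about sums over primes, and we do not treat $\FF_q[t]$ for odd $q$.

\subsection*{Convention} All objects may depend on $N$, and $o(1)$ refers to $N\to\infty$. We keep $L=\lceil\log_2N\rceil$. A positive number is \emph{small} if it is at most $L^{o(1)}$, and \emph{moderate} if it is at most $\exp(L^{o(1)})$. An interval is \emph{long} if its length is at least $N/M$ for a moderate $M$. Each statement holds for an arbitrary choice of data for each $N$, so it holds uniformly over families obeying common bounds. Implied constants are absolute unless indicated otherwise, and $c>0$ is an absolute constant which may change from line to line.

\subsection*{Notation} We write $\EE$ and $\PP$ for averages and probabilities, taken with respect to the uniform measure unless another is specified. The range $n\le X$ means $1\le n\le X$, and $[k]=\{1,\dots,k\}$. Boolean functions are regarded as $\FF_2$-valued in linear algebra and as real-valued in averages. A function is identified with the operator of multiplication by it.

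\section{Proof structure}

The usual way to prove \eqref{eq:orth} is the criterion of K\'atai \cite{Kat} and Bourgain, Sarnak and Ziegler \cite{BSZ}, which asks that the dilates of $F$ by distinct primes be uncorrelated. We use a variant which only requires us to understand sequences whose dilates are nearly equal.

\begin{definition}
A function $F\colon\ZZ\to\{0,1\}$ is \emph{simple} if $F(n)$ is computed from the digits of $n\bmod2^L$ by a circuit of bounded depth and moderate size. A function with a bounded number of values is simple if the indicator of each level set is simple.
\end{definition}

\begin{lemma}\label{lem:closure}
Any function of boundedly many simple functions is simple. If $F$ is simple, $m$ is a moderate integer and $a\in\ZZ$, then $n\mapsto F(mn+a)$ is simple.
\end{lemma}
\begin{proof}
The first claim is clear. Addition and subtraction modulo $2^L$ have circuits of bounded depth and polynomial size. To multiply by $m<2^\ell$, cut $n$ into blocks of $\ell$ digits and multiply each block by $m$ using a table of size $2^{O(\ell)}$. The products coming from even blocks do not overlap, nor do those coming from odd blocks, so one addition remains.
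\end{proof}

Most of the paper is devoted to the following statement. A dichotomy of a similar kind, between K\'atai's criterion and almost periodicity, is proved for semimultiplicative sequences in \cite{Kon}.

\begin{alphatheorem}\label{thm:C}
For every simple $G\colon\ZZ\to[-1,1]$ there is a moderate $R_0\to\infty$ with the following property. Fix $\delta\in(0,1)$. Let $R\ge R_0$ be moderate, and let $X\le N$ with $N/X$ moderate. Suppose that $\cP\subset[R,(1+\delta)R]$ is a set of at least $R/L$ odd integers such that
\begin{equation}\label{eq:close}
\EE_{y\le X/R}|G(\rho y)-G(\rho'y)|^2\le\delta\quad\text{for all }\rho,\rho'\in\cP .
\end{equation}
Then $\left|\EE_{n\le X}\mu(n)G(n)\right|\ll\delta^c+o(1)$.
\end{alphatheorem}

\begin{proof}[Proof of Theorem \ref{thm:B} assuming Theorem \ref{thm:C}]
Suppose that, along a subsequence, $|\EE_{n\le N}\mu(n)F_N(n)|\ge\e>0$. Put $K=2/\e$ and
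\[
\Phi(G,X)=\EE_{n\le X}\big(G(n)^2-K\mu(n)G(n)\big).
\]
For $|G|\le1$ we have $\Phi\ge-K$. With a suitable sign, $\Phi(\pm F_N,N)\le-1$. Choose $\delta$ sufficiently small in terms of $\e$, and then $\kappa\le\delta$ sufficiently small in terms of both.

Suppose that $G\colon\ZZ\to[-1,1]$ is simple, $N/X$ is moderate and $\Phi(G,X)\le-1$. We will find another such pair with $\Phi$ smaller by at least $\delta/50$. After boundedly many repetitions this gives a contradiction.

Take $R_0$ from Theorem \ref{thm:C}. By Mertens' theorem there is a moderate $R_1=R_0(1+\kappa)^j$ such that the reciprocals of the primes in $[R_0,R_1)$ have sum $\Lambda\ge\kappa^{-2}$. Put $u=G^2-K\mu G$. The Tur\'an--Kubilius inequality and Cauchy--Schwarz give
\[
\Phi(G,X)=\frac1\Lambda\sum_{\substack{R_0\le\rho<R_1\\ \rho\text{ prime}}}\frac1\rho\EE_{y\le X/\rho}u(\rho y)+O(K\kappa).
\]
Split $[R_0,R_1)$ into intervals $[R,(1+\kappa)R)$. Replacing $1/\rho$ by $1/R$ and $X/\rho$ by $X/R$ costs $O(K\kappa)$. Hence the set $\cP_0$ of primes in one of these intervals satisfies
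\[
\EE_{\rho\in\cP_0}\EE_{y\le X/R}u(\rho y)\le\Phi(G,X)+O(K\kappa).
\]
By the prime number theorem, $|\cP_0|\ge2R/L$ for large $N$.

For $\rho,\rho'\in\cP_0$ let $G_{\rho,\rho'}(y)=-\frac12(G(\rho y)+G(\rho'y))$, and let $\Delta(\rho,\rho')$ be the average in \eqref{eq:close}. Since $\mu(\rho y)=-\mu(y)$ unless $\rho\mid y$, the parallelogram law gives
\begin{equation}\label{eq:decr}
\EE_{\rho,\rho'}\Phi(G_{\rho,\rho'},X/R)\le\Phi(G,X)-\frac14\EE_{\rho,\rho'}\Delta(\rho,\rho')+O(K\kappa)+o(1).
\end{equation}
Suppose that $\EE\Delta\le\delta/8$. Then for some $\rho_0$, at least half of the $\rho\in\cP_0$ have $\Delta(\rho,\rho_0)\le\delta/4$, and these primes satisfy \eqref{eq:close}. For large $N$, Theorem \ref{thm:C} then contradicts the bound $\EE_{n\le X}\mu(n)G(n)\ge1/K$, which follows from $\Phi\le-1$. So $\EE\Delta>\delta/8$, and \eqref{eq:decr} provides the required pair $(G_{\rho,\rho'},X/R)$.
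\end{proof}

We outline the proof of Theorem \ref{thm:C}. Restrict a simple function to a cube $n+\sum_iw_i\xi_i$, $w\in\{0,1\}^k$, where the $\xi_i$ occupy different digits. Multiplication by this restriction almost preserves the spaces of polynomials in $w$ of any given degree (Section \ref{sec:rank}). We think of the direction $\xi=(\xi_i)$ as stable. In Section \ref{sec:stable} we show that a sum of two stable directions is stable, and that two stable directions differing by a constant tuple yield an approximate period.

Under \eqref{eq:close}, each $\rho\in\cP$ supplies its own stable directions for one and the same function. A linear relation among five elements of $\cP$ then yields many approximate periods. These force $G$ to be concentrated on Walsh functions of low order, where Bourgain's estimate applies.

\section{The polynomial M\"obius function}

In this section we show that $\mu_2$ is simple. The first lemma is a familiar consequence of the Frobenius identity; compare \cite{HV}.

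\begin{lemma}\label{lem:rem}
Let $f,g\in\FF_2[t]$, with $f$ monic of degree $s$ and $\deg g<s$. For $i<s$ and $j\le T$, the coefficients of $t^ig^j\bmod f$ are polynomials of degree $O(\log(2sT))$ in the coefficients of $f$ and $g$.
\end{lemma}
\begin{proof}
The power $g^j$ is a product of at most $1+\log_2T$ factors $g(t^{2^\nu})$. Let $f^*(z)=z^sf(1/z)$ and take the least $e$ with $2^e>s(T+1)$. For $m\le s(T+1)$, the coefficients of the quotient of $t^m$ by $f$ are among the first $2^e$ coefficients of $1/f^*$. Finally,
\begin{equation}\label{eq:series}
1/f^*(z)\equiv\prod_{\nu<e}f^*(z^{2^\nu})\pmod{z^{2^e}}. \qedhere
\end{equation}
\end{proof}

We also need the Stickelberger--Swan theorem \cite{Swa}. It states that if $\tilde f\in\ZZ[t]$ is monic of degree $s$, and its reduction modulo $2$ is a product of $\omega$ distinct irreducible polynomials, then $\omega\equiv s\pmod2$ if and only if $\operatorname{disc}\tilde f\equiv1\pmod8$.

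\begin{proposition}\label{prop:mu2}
The function $n\mapsto\mu_2(n\bmod2^L)$, where $\mu_2(0)=0$, is simple.
\end{proposition}
\begin{proof}
We treat all values of $s=\deg f_n$ in parallel and select the right one at the end. So let $f=f_n$ have degree $s\ge1$, and let $h$ be the output of the inversion gate on $(f,f')$. Then $f$ is squarefree if and only if $f'h\equiv1\pmod f$. By Lemma \ref{lem:rem}, this is a conjunction of $s$ equations of degree $O(\log 2s)$ in the bits of $f$ and $h$.

Assume that $f$ is squarefree. Only even powers of $t$ occur in $f'$, so $f'=u^2$. Lift $f,u,h$ to polynomials $\tilde f,\tilde u,\tilde h\in\ZZ[t]$ with coefficients $0$ and $1$. Then $\tilde f'=\tilde u^2+2v$. Using $n_i^2=n_i$, we see that the coefficients of $v$ are integer polynomials of degree at most $2$ in the digits $n_i$.

The element $\tilde u$ is a unit in $(\ZZ/8\ZZ)[t]/(\tilde f)$, so the square of its norm is $1$. Let $Z$ be the matrix of multiplication by $v\tilde u^{-2}$ in this ring. Up to the sign $(-1)^{s(s-1)/2}$, the discriminant of $\tilde f$ is the norm of $\tilde f'$, which is congruent modulo $8$ to
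\[
\det(1+2Z)\equiv1+2\sum_iZ_{ii}+4\sum_{i<j}(Z_{ii}Z_{jj}-Z_{ij}Z_{ji}).
\]
Only $Z\bmod4$ matters here. If $b$ is an inverse of $a$ modulo $2$, then $b(2-ab)$ is an inverse of $a$ modulo $4$. Thus $\tilde u^{-2}\equiv\tilde h(2-\tilde u^2\tilde h)\pmod 4$. The same step applied to \eqref{eq:series} lets us divide by $\tilde f$ modulo $4$. So $\operatorname{disc}\tilde f\bmod8$ is given by an integer polynomial of degree $O(\log2s)$ in the bits of $f$ and $h$.

Write this polynomial modulo $8$ as a sum of monomials, with repetitions. By Lucas' theorem, its three lowest binary digits are the elementary symmetric functions of degrees $1$, $2$ and $4$ of these monomials, taken modulo $2$. Hence they have degree $O(\log2s)$ over $\FF_2$. Any polynomial of this degree has a circuit of depth $2$ and size $\exp(O(\log^2L))$.
\end{proof}

Theorem \ref{thm:A} follows by applying Theorem \ref{thm:B} to the two non-zero level sets of $\mu_2$.

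\section{Preliminaries}

In this section we collect some linear algebra and one arithmetic construction. For a finite set $\Omega$, a function $\varphi\colon\Omega\to\FF_2$ and a subspace $U\subset\FF_2^\Omega$, define the \emph{defect}
\[
\df(\varphi,U)=\dim\big((U+\varphi U)/U\big).
\]
It equals the codimension in $U$ of $\{u\in U:\varphi u\in U\}$. The following rules are immediate from these two descriptions.

\begin{lemma}\label{lem:def}
\begin{enumerate}
\item Both $\df(\varphi,U+U')$ and $\df(\varphi,U\cap U')$ are at most $\df(\varphi,U)+\df(\varphi,U')$.
\item If $U_0\subset U$, then $\df(\varphi,U)\le\df(\varphi,U_0)+\dim(U/U_0)$.
\item We have $\df(\varphi,U)\le\df(\varphi',U)+|\supp(\varphi-\varphi')|$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:sym}
If $U\subset\FF_2^\Omega$ is invariant under a transitive group of permutations of $\Omega$, then $\dim(\varphi U)\ge\PP(\varphi=1)\dim U$ for every $\varphi$.
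\end{lemma}
\begin{proof}
Choose a set of $\dim U$ points on which elements of $U$ take arbitrary values. Every translate of this set has the same property. Some translate has at least a proportion $\PP(\varphi=1)$ of its points in $\supp\varphi$.
\end{proof}

Now let $\Omega=\{0,1\}^k$, and identify its points with subsets of $[k]$. Let $V_m$ be the span of the monomials $w^A=\prod_{i\in A}w_i$ with $|A|\le m$, and let $\Omega_a=\{w:|w|=a\}$. We use the following formula, valid over any field \cite{Wil,HR}:
\begin{equation}\label{eq:hilbert}
\dim\big(V_m|_{\Omega_a}\big)=\binom km\qquad\text{for }m\le\min(a,k-a).
\end{equation}
Given a power of two $Q$, define $W_a\colon\FF_2^{\Omega_a}\to\FF_2^{\Omega_{a+Q}}$ by
\[
W_a\psi(y)=\sum_{x\in\Omega_a,\ x\subset y}\psi(x).
\]

\begin{lemma}\label{lem:slice}
Let $2a+Q\le k$.
\begin{enumerate}
\item If $\psi\in V_a$ vanishes on $\Omega_a$, then $\psi|_{\Omega_{a+Q}}\in V_{a-Q}|_{\Omega_{a+Q}}$.
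\item We have $\rk W_a\ge\binom ka-\binom k{a-Q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|A|\le a$ we have $W_aw^A=\binom{a+Q-|A|}Qw^A$. By Lucas' theorem the coefficient is odd when $|A|>a-Q$. So for $\psi\in V_a$, the function $W_a\psi-\psi$ on $\Omega_{a+Q}$ has degree at most $a-Q$. This gives (\textit{i}), and together with \eqref{eq:hilbert} it gives (\textit{ii}).
\end{proof}

As in \cite{Kon}, we will enforce divisibility by altering digits at distant positions. A set of integers is \emph{$S$-spaced} if any two of its elements differ by at least $S$.

\begin{lemma}\label{lem:sparse}
Let $P>1$ be odd and moderate, and let $k,S$ be small integers. There is a small $a_0$ such that for every $\gamma\in\ZZ$ one can find
\[
\zeta_i=\sum_{j\in\cJ_i}\pm2^j\equiv\gamma\pmod P\qquad(i\in[k]),
\]
where the sets $\cJ_i$ are disjoint and their union is an $S$-spaced subset of $[0,a_0]$.
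\end{lemma}
\begin{proof}
Put $u=\lceil\log_2P\rceil$. For any power of two $x$, two subset sums of $1,x,\dots,x^u$ agree modulo $P$. Dividing their difference by its lowest term, we get
\[
1\equiv\sum_{m=1}^u\epsilon_m(x)x^m\pmod P,\qquad\epsilon_m(x)\in\{0,\pm1\}.
\]
Write $\gamma\equiv\sum_{e<u}\gamma_e2^e$ with $\gamma_e\in\{0,1\}$. Number the pairs $(i,e)$ by $\nu=\nu(i,e)\in[ku]$, put $x_\nu=2^{(S+u)(ku^2+\nu)}$, and let
\[
\zeta_i=\sum_{e<u}\gamma_e2^e\sum_{m=1}^u\epsilon_m(x_{\nu(i,e)})\,x_{\nu(i,e)}^m .
\]
Since $1\le m\nu\le ku^2$, the number $m(ku^2+\nu)$ determines $m$ and $\nu$. So the exponents that occur are distinct, $S$-spaced and small.
\end{proof}

\section{Rank degree}\label{sec:rank}

Razborov \cite{Raz} and Smolensky \cite{Smo} approximate circuits without inversion gates by polynomials of low degree. In this section we show that circuits with inversion gates still act like such polynomials, up to an error of small rank.

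\begin{definition}
A function $\varphi\colon\{0,1\}^k\to\FF_2$ belongs to $\cT(D,\delta)$ if for every $m$ there is a subspace $E$ with $\dim E\le\delta2^k$ and $\varphi V_m\subset V_{m+D}+E$.
\end{definition}

The variables $w_i$ lie in $\cT(1,0)$. Under addition the errors $\delta$ add, and under multiplication both parameters add. Hence a polynomial of degree at most $d$ in $s$ elements of $\cT(D,\delta)$ lies in $\cT(dD,(2s+2)^d\delta)$. Changing a function on a proportion $\delta'$ of the cube adds at most $\delta'$ to the error.

\begin{proposition}\label{prop:circuit}
Let $S\ge2$ and $0<\delta<1/2$. Every output of a circuit of depth $\Delta$ and size at most $S$ lies in $\cT(D,\delta)$ for some $D\ll_\Delta(\log(S/\delta))^{O_\Delta(1)}$.
\end{proposition}
\begin{proof}
We induct on $\Delta$. Put $T=\lceil2S^2/\delta\rceil$, and let $d$ be a sufficiently large constant multiple of $\log(S/\delta)$. Apply the inductive hypothesis to the inputs of the top gate, with an error $\delta_1$ such that
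\[
\delta_2:=(2S+2)^d\delta_1=\frac{\delta}{2TS^2}.
\]
Note that $\log(1/\delta_1)\ll\log^2(S/\delta)$. So, for some $D$ of the required size, every polynomial of degree at most $d$ in these inputs lies in $\cT(D,\delta_2)$. This settles NOT and XOR gates. It also settles AND gates, since by \cite{Raz} such a gate agrees on all but a proportion $\delta/2$ of the cube with a polynomial of degree $\lceil\log_2(2/\delta)\rceil$ in its inputs.

Consider an inversion gate with inputs $f_w,g_w$ and output $h_w$, where $w\in\{0,1\}^k$ and $\deg f_w=s$. Using the basis $1,t,\dots,t^{s-1}$, identify
\[
\cA=\bigoplus_w\FF_2[t]/(f_w)
\]
with the space of $s$-tuples of functions on the cube. Let $\Gamma$ be multiplication by $g$ on $\cA$. By Lemma \ref{lem:rem}, for $j\le T$ the operator $\Gamma^j$ is an $s\times s$ matrix with entries in $\cT(D,\delta_2)$.

Fix $m$ and consider the increasing chain $U_j=\sum_{i\le j}\Gamma^i(V_m^s)$. For some $j<T$ we have $\dim(U_{j+1}/U_j)\le e:=s2^k/T$. The space $U=U_j$ satisfies
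\begin{equation}\label{eq:sandwich}
V_m^s\subset U\subset V_{m+D}^s+E,\qquad\dim E\le Ts^2\delta_22^k,
\end{equation}
and $\dim((U+\Gamma U)/U)\le e$. By induction on the number of conditions, the subspace
\[
U'=\{v\in U:\Gamma^iv\in U\text{ for }1\le i\le s+1\}
\]
has codimension at most $(s+1)e$ in $U$.

We have $\cA=\ker\Gamma^{s+1}\oplus\operatorname{im}\Gamma^{s+1}$. Multiplication by $h$ kills the first summand, and $h\Gamma^{s+1}=\Gamma^s$. Therefore
\[
U''=(U'\cap\ker\Gamma^{s+1})\oplus\Gamma^{s+1}U'
\]
is a subspace of $U$ with the same dimension as $U'$, and $hU''=\Gamma^sU'\subset U$. It follows that $hU\subset U+E'$ with $\dim E'\le(s+1)e$.

Apply this to $V_m\cdot1\subset U$, use \eqref{eq:sandwich}, and take the coefficient of $t^i$. We find that each coefficient of $h$ lies in $\cT(D,\,s(s+1)/T+Ts^2\delta_2)\subset\cT(D,\delta)$.
\end{proof}

Call $\xi\in\ZZ^k$ \emph{separated} if $\xi_i=\xi_i^+-\xi_i^-$ with $\xi_i^\pm\ge0$, where no two of the $\xi_i^+$ have a digit $1$ in the same position, and likewise for the $\xi_i^-$.

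\begin{corollary}\label{cor:simple}
For every simple $B\colon\ZZ\to\{0,1\}$ there is a small $D$ such that, for all $k$, all $n\in\ZZ$ and all separated $\xi\in\ZZ^k$, the function $\varphi(w)=B(n+\sum_iw_i\xi_i)$ lies in $\cT(D,1/L)$. In particular, for all $m$ and $k\ge1$,
\begin{equation}\label{eq:smalldef}
\df(\varphi,V_m)\ll\big(D/\sqrt k+1/L\big)2^k .
\end{equation}
\end{corollary}
\begin{proof}
Each digit of $\sum_iw_i\xi_i^\pm$ is either $0$ or one of the $w_i$. So $\varphi$ is computed by the circuit for $B$, preceded by one addition and one subtraction. For \eqref{eq:smalldef}, use $\dim(V_{m+D}/V_m)\ll D2^k/\sqrt k$.
\end{proof}

Next we show that simple functions cannot detect odd moduli. The argument adapts Heged\H{u}s's lemma \cite{Heg} and its robust form, due to Srinivasan \cite{Sri}, to the classes $\cT(D,\delta)$.

\begin{proposition}\label{prop:residue}
Let $H\colon\ZZ\to\{0,1\}$ be simple, let $q$ be odd and moderate, and let $I$ be a long interval. Then the average of $H$ over any residue class modulo $q$ in $I$ is $\EE_{n\in I}H(n)+o(1)$.
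\end{proposition}
\begin{proof}
Take $D$ from Corollary \ref{cor:simple}, and a small power of two $Q\ge D^2$ with $Q\to\infty$. Put $k=2\lfloor Q^2/\log Q\rfloor$ and $a=(k-Q)/2$, so that $|\Omega_a|=|\Omega_{a+Q}|=\binom ka$. Since $DQ/k\to0$ and $Q^2/k\asymp\log Q$, we have
\[
\binom k{a-D}=(1-o(1))\binom ka,\qquad\binom k{a-Q}=o\left(\binom ka\right),\qquad\binom ka\ge\frac{2^k}{Q^{O(1)}} .
\]

Let $\varphi\in\cT(D,1/L)$. Consider those $\psi\in V_{a-D}$ for which $\varphi\psi$ lies in $V_a$ and vanishes on $\Omega_a$. They form a subspace of codimension at most $2^k/L+|\Omega_a\cap\supp\varphi|$, and Lemma \ref{lem:slice}(\textit{i}) applies to each such product $\varphi\psi$. Combining this with Lemma \ref{lem:sym} and \eqref{eq:hilbert}, we get
\[
\binom k{a-D}\EE_{\Omega_{a+Q}}\varphi\le\dim\big(\varphi V_{a-D}|_{\Omega_{a+Q}}\big)\le\frac{2^k}L+\binom ka\EE_{\Omega_a}\varphi+\binom k{a-Q}.
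\]
Hence
\begin{equation}\label{eq:heg}
\EE_{\Omega_{a+Q}}\varphi\le\EE_{\Omega_a}\varphi+o(1).
\end{equation}

Let $r,r'$ be two residues, and solve $Qx\equiv r'-r\pmod q$. Let $u=\lceil\log_2q\rceil$, and choose $\xi_i=c_i2^{iu}\equiv x\pmod q$ with $0\le c_i<q$. This tuple is separated and its sum is moderate. Apply \eqref{eq:heg} to $\varphi(w)=H(n+\sum_iw_i\xi_i)$, and average over $n\in I$ with $n\equiv r-ax\pmod q$. The average of $H$ on the class $r'$ is then at most its average on the class $r$, plus $o(1)$. As $r$ and $r'$ were arbitrary, we are done.
\end{proof}

\section{Stable directions}\label{sec:stable}

Throughout this section $b\colon\ZZ\to\{0,1\}$ is an arbitrary function, $I$ is an interval, and $k\to\infty$. All tuples $\xi\in\ZZ^k$ are assumed to satisfy $\sum_i|\xi_i|=o(|I|)$. So shifting $n\in I$ by a bounded number of their subset sums changes bounded averages by $o(1)$.

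\begin{definition}
Let $Z\subset[k]$ contain each index independently with probability $2/3$. For $w\in\{0,1\}^Z$ put $b_{n,Z,\xi}(w)=b(n+\sum_{i\in Z}w_i\xi_i)$. The \emph{instability} of $\xi$ is
\[
\sigma(\xi)=\max_m\EE_{n\in I}\EE_Z2^{-|Z|}\df(b_{n,Z,\xi},V_m).
\]
\end{definition}

\begin{proposition}\label{prop:sum}
If $\sigma(\xi),\sigma(\xi')\le\eta\le1$, then $\sigma(\xi+\xi')\ll\eta^{1/9}+o(1)$.
\end{proposition}
\begin{proof}
Put $z_i(0)=0$, $z_i(1)=\xi_i$, $z_i(2)=\xi_i+\xi_i'$, and
\[
\varphi_n(x)=b\Big(n+\sum_iz_i(x_i)\Big),\qquad x\in\{0,1,2\}^k .
\]
Let $Y$ be a subspace of the three-dimensional space of functions on $\{0,1,2\}$. Extend a basis of $Y$ to a basis of the whole space. Let $\Fil_m(Y)$ be spanned by the $k$-fold tensor products of basis vectors in which at most $m$ factors lie outside $Y$. This space does not depend on the basis, since it is spanned by all pure tensors having at least $k-m$ factors in $Y$. Put
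\[
\tau(Y)=\max_m\EE_{n\in I}3^{-k}\df(\varphi_n,\Fil_m(Y)).
\]

For distinct letters $\alpha,\beta$, let $Y_{\alpha\beta}$ consist of the functions with equal values at $\alpha$ and $\beta$. Partition $\{0,1,2\}^k$ into cubes according to the set $Z=\{i:x_i\in\{\alpha,\beta\}\}$. If $\gamma$ is the third letter, the basis $1_{\{\alpha,\beta\}},1_{\{\gamma\}},1_{\{\beta\}}$ shows that $\Fil_m(Y_{\alpha\beta})$ is the direct sum of the spaces $V_m$ of these cubes. Therefore, up to errors $o(1)$,
\[
\tau(Y_{01})=\sigma(\xi),\qquad\tau(Y_{12})=\sigma(\xi'),\qquad\tau(Y_{02})=\sigma(\xi+\xi').
\]
Also $\tau(\langle1_{\{1\}}\rangle)=0$, because the corresponding spaces are spanned by indicators of points.

Fix any basis $y_0,y_1,y_2$. Let $N_1,N_2$ count the factors $y_1,y_2$ in a tensor product of basis vectors, and write $[\,\cdot\,]$ for the span of the products satisfying a given condition. We claim that if all the spaces $[N_1\le m]$ and $[N_2\le m]$ have average defect at most $\eta3^k$, then all the spaces $[N_1+N_2\le m]$ have average defect $O(\eta^{1/3}+k^{-1/2})3^k$.

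To see this, let $0<\theta\le1$ and $d=\lceil\theta\sqrt k\rceil$. Put
\[
U_0=\sum_a\,[N_1\le a]\cap[N_2\le m-a]\ \subset\ [N_1+N_2\le m],
\]
where $a$ runs over the multiples of $d$ with $|a-k/3|\le\sqrt{k/\theta}+d$. There are $O(\theta^{-3/2})$ terms. A product with $N_1+N_2\le m$ lies in $U_0$ unless $|N_1-k/3|>\sqrt{k/\theta}$ or $m-d<N_1+N_2\le m$. Both $N_1$ and $N_1+N_2$ are binomially distributed, so these exceptions form a proportion $O(\theta+k^{-1/2})$ of all products. Lemma \ref{lem:def} with $\theta=\eta^{1/3}$ proves the claim. The same argument proves it with $\ge$ in place of $\le$ throughout.

First apply the claim with $y_0=1$, $y_1=1_{\{1,2\}}$, $y_2=1_{\{2\}}$. Here
\begin{gather*}
\Fil_m(Y_{01})=[N_1\le m],\qquad\Fil_m(Y_{12})=[N_2\le m],\\
\Fil_m(\langle1\rangle)=[N_1+N_2\le m].
\end{gather*}
So $\tau(\langle1\rangle)\ll\eta^{1/3}+o(1)$. Now apply it with $y_0=1_{\{2\}}$, $y_1=1$, $y_2=1_{\{1\}}$. Here
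\begin{gather*}
\Fil_m(\langle1\rangle)=[N_1\ge k-m],\qquad\Fil_m(\langle1_{\{1\}}\rangle)=[N_2\ge k-m],\\
\Fil_m(Y_{02})=[N_1+N_2\ge k-m].
\end{gather*}
So $\tau(Y_{02})\ll\eta^{1/9}+o(1)$.
\end{proof}

\begin{proposition}\label{prop:shift}
Let $Q$ be the power of two in $[\sqrt k,2\sqrt k)$. Suppose that $\xi_i'=\xi_i+h$ for all $i$, and that $\sigma(\xi),\sigma(\xi')\le\eta\le1$. Then
\[
\PP_{n\in I}\big(b(n+Qh)\ne b(n)\big)\ll\eta^{2/3}+o(1).
\]
\end{proposition}
\begin{proof}
We work on the cube $\{0,1\}^Z$. Let $\Pi_m$ be the projection onto $V_m$ along the span of the monomials of degree greater than $m$. That span consists of the functions vanishing on $\{|w|\le m\}$, so it is invariant under multiplication by any $\varphi$. Hence the commutator $[\varphi,\Pi_m]$ has rank $\df(\varphi,V_m)$. Define
\[
\Theta=\sum_{j\ge1}(1-\Pi_{jQ-1}).
\]
By Lucas' theorem, $\Theta w^A=\lfloor|A|/Q\rfloor w^A=\binom{|A|}Qw^A$.

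Let $\lambda\ge1$. There are $O(\lambda)$ terms in $\Theta$ with $|jQ-k/3|\le\lambda\sqrt k$. The sum of the other terms acts as one fixed scalar on all $w^A$ with $\big||A|-k/3\big|\le\lambda\sqrt k$. On average over $Z$, the remaining monomials form a proportion $O(\lambda^{-2})$, by Chebyshev's inequality. Taking $\lambda=\eta^{-1/3}$, we get
\begin{equation}\label{eq:theta}
\EE_n\EE_Z2^{-|Z|}\rk[\varphi,\Theta]\ll\eta^{2/3}
\end{equation}
for $\varphi=\varphi_n:=b_{n,Z,\xi}$, and also for $\varphi=\varphi'_n:=b_{n,Z,\xi'}$.

The indicator of a point $x$ is $\sum_{A\supseteq x}w^A$. So the $(y,x)$ entry of $\Theta$ in the basis of points vanishes unless $x\subset y$. In that case, with $r=|y|-|x|$, it equals
\[
\sum_i\binom ri\binom{|x|+i}Q\equiv\binom{|x|}{Q-r}\pmod2 .
\]
Thus $\Theta$ raises $|w|$ by at most $Q$, and its block from $\Omega_a$ to $\Omega_{a+Q}$ is $W_a$. The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. Therefore
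\begin{equation}\label{eq:blocks}
\sum_a\rk(\varphi W_a-W_a\varphi)\le\rk[\varphi,\Theta].
\end{equation}

The function $\varphi'_{n-ah}$ equals $\varphi_n$ on $\Omega_a$ and equals $\varphi_{n+Qh}$ on $\Omega_{a+Q}$. So the $a$-th terms of \eqref{eq:blocks} for $\varphi'_{n-ah}$ and for $\varphi_n$ involve operators whose difference is $(\varphi_{n+Qh}-\varphi_n)W_a$. Shifting $n$ by $ah$ changes the average of the $a$-th rank by $o(|\Omega_a|)$. Hence \eqref{eq:theta} gives
\[
\EE_Z2^{-|Z|}\sum_a\EE_n\rk\big((\varphi_{n+Qh}-\varphi_n)W_a\big)\ll\eta^{2/3}+o(1).
\]
Let $\pi$ be the probability that we wish to bound. The image of $W_a$ is invariant under permutations of $Z$. So by Lemma \ref{lem:sym}, the inner average is at least $(\pi-o(1))\rk W_a$. Finally, $|Z|\ge k/2$ with probability $1-o(1)$, and then Lemma \ref{lem:slice}(\textit{ii}) gives
\[
\sum_a\rk W_a\ge\sum_{(|Z|-3Q)/2<a\le(|Z|-Q)/2}\binom{|Z|}a\gg2^{|Z|}. \qedhere
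\]
\end{proof}

\section{Proof of the main theorem}

It remains to prove Theorem \ref{thm:C}. The last ingredient is Bourgain's estimate \cite{Bou1} for the Walsh functions $\chi_A(n)=(-1)^{\sum_{j\in A}n_j}$: for all large $L'$,
\begin{equation}\label{eq:bourgain}
\max_{A\subset\{0,\dots,L'-1\}}\Big|2^{-L'}\sum_{1\le n<2^{L'}}\mu(n)\chi_A(n)\Big|\le2^{-L'^{1/10}} .
\end{equation}
The multiplier $s$ constructed below hides a count in a single digit of a product, as in the classical reductions from counting to multiplication; compare \cite{Bus}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
For $\theta\in[-1,1]$ let $B_\theta$ be the indicator of $\{G>\theta\}$. There are only boundedly many distinct functions $B_\theta$. Let $D\ge\log L$ be a small integer for which Corollary \ref{cor:simple} holds for all of them. Put
\[
k=D^3,\qquad M=3k^6,\qquad T=2^\ell\in(kL^2,2kL^2],\qquad S=(2M+1)\ell,
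\]
and $R_0=2^{2S}$. Let $Q$ be as in Proposition \ref{prop:shift}. Call an integer \emph{sparse} if it has the form $\sum_{j\in\cJ}c_j2^j$, where $\cJ$ is an $S$-spaced set of non-negative integers and $|c_j|<T$.

\medskip\noindent\textit{Step 1: a linear relation.}
For $\iota\in[k^2]$ put $a_\iota=\iota+2k^2\iota^2\le M$. The differences
\[
a_\iota-a_{\iota'}=(\iota-\iota')\big(1+2k^2(\iota+\iota')\big),\qquad\iota\ne\iota',
\]
are all distinct, since the residue modulo $2k^2$ determines $\iota-\iota'$. Split $[k^2]$ into $k$ groups of size $k$. For each of the $2^k$ unions $A$ of groups, let $s_A=\sum_{\iota\in A}T^{a_\iota}$.

Fix $\rho_1\in\cP$ and a power of two $J\in(2R,4R]$. The set $\{J\rho+\rho':\rho,\rho'\in\cP\}$ has at least $R^2/L^2$ elements. Its translates by the numbers $s_A\rho_1$ all lie in $[0,10R^2]$. Since $2^k\ge L^3$ for large $N$, two of these translates meet. So there are $A\not\subset A'$ and $\rho_2,\dots,\rho_5\in\cP$, not necessarily distinct, such that $s=s_A-s_{A'}$ satisfies
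\begin{equation}\label{eq:relation}
s\rho_1=J(\rho_2-\rho_3)+(\rho_4-\rho_5).
\end{equation}
Write $s=\sum_\iota\epsilon_\iota T^{a_\iota}$ with $\epsilon_\iota\in\{0,\pm1\}$. Let $i$ run over one group contained in $A\setminus A'$, and put $\alpha_i=T^{M-a_i}$. Then
\begin{equation}\label{eq:sidon}
s\alpha_i=T^M+\beta_i,\qquad\beta_i=\sum_{\iota\ne i}\epsilon_\iota T^{M+a_\iota-a_i}.
\end{equation}
The exponents of $T$ in the $\beta_i$ lie in $[0,2M]$ and are distinct for distinct pairs $(i,\iota)$. Consequently, the $k$-tuples $(\alpha_i\gamma)_i$ and $(\beta_i\gamma)_i$ are separated whenever $\gamma$ is sparse.

Now fix $\theta$, write $B=B_\theta$, and put
\[
\eta=\eta_\theta=\delta+\sum_{j=2}^5\PP_{y\le X/R}\big(B(\rho_1y)\ne B(\rho_jy)\big).
\]
We will show that
\begin{equation}\label{eq:goal}
\Big|\EE_{n\le X}\mu(n)B(n)\Big|\ll\eta^c+o(1).
\end{equation}
This suffices. Indeed, $G=-1+\int_{-1}^1B_\theta\,d\theta$, and $\int_{-1}^1\eta_\theta\,d\theta\ll\delta^{1/2}$ by \eqref{eq:close}. So the theorem follows from \eqref{eq:goal}, Jensen's inequality and the prime number theorem.

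Call $h$ an \emph{almost period} if $\PP_{n\le X}(B(n+h)\ne B(n))\ll\eta^c+o(1)$.

\medskip\noindent\textit{Step 2: almost periods divisible by $P$.}
Let $P=\rho_1\cdots\rho_5$ and $r_j=P/\rho_j$. Put $b_j(z)=B(r_jz)$ and $I=[1,X/R^4]$. For $j\ne1$ let $q=P/(\rho_1\rho_j)$, so that $b_1(z)=B(\rho_jqz)$ and $b_j(z)=B(\rho_1qz)$. Apply Proposition \ref{prop:residue} to the simple function $|B(\rho_1y)-B(\rho_jy)|$, the modulus $q$, and the interval $[1,qX/R^4]$. This interval has length $(1+O(\delta))X/R$, so
\begin{equation}\label{eq:agree}
\PP_{z\in I}\big(b_j(z)\ne b_1(z)\big)\ll\eta+o(1).
\end{equation}

Let $\gamma$ be a sparse multiple of $P$ with $|\gamma|\le X/R^2$. Define integer tuples by
\[
\xi^{(1)}_i=\frac{\beta_i\gamma}{r_1},\quad
\xi^{(2)}_i=\frac{J\alpha_i\gamma}{r_2},\quad
\xi^{(3)}_i=-\frac{J\alpha_i\gamma}{r_3},\quad
\xi^{(4)}_i=\frac{\alpha_i\gamma}{r_4},\quad
\xi^{(5)}_i=-\frac{\alpha_i\gamma}{r_5}.
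\]
Their entries are $O(R^{-1/2}|I|)$, so Section \ref{sec:stable} applies to them. Each tuple $r_j\xi^{(j)}$ is separated. By \eqref{eq:smalldef}, the instability of $\xi^{(j)}$ for the function $b_j$ is $o(1)$. By \eqref{eq:agree} and Lemma \ref{lem:def}(\textit{iii}), its instability for $b_1$ is $O(\eta)+o(1)$.

Multiplying \eqref{eq:relation} by $\alpha_i\gamma/P$ and using \eqref{eq:sidon}, we obtain
\[
\xi_i^{(2)}+\xi_i^{(3)}+\xi_i^{(4)}+\xi_i^{(5)}=\xi_i^{(1)}+\frac{T^M\gamma}{r_1}\qquad\text{for every }i.
\]
By three applications of Proposition \ref{prop:sum}, the tuple on the left has instability $O(\eta^c)+o(1)$ for $b_1$. Proposition \ref{prop:shift} now gives
\[
\PP_{z\in I}\big(B(r_1z+QT^M\gamma)\ne B(r_1z)\big)\ll\eta^c+o(1).
\]
Apply Proposition \ref{prop:residue} again, to the function $|B(n+QT^M\gamma)-B(n)|$ and the modulus $r_1$. Since $X\le r_1X/R^4\ll X$, we conclude that $QT^M\gamma$ is an almost period.

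\medskip\noindent\textit{Step 3: removing the factor $P$.}
Take $a_0$ from Lemma \ref{lem:sparse}. Let
\[
\gamma=\sum_{j\in\cJ}c_j2^j\le\frac X{2kR^2},\qquad0\le c_j<L^2,
\]
where $\cJ$ is $S$-spaced and its elements are at least $a_0+S$. Let $\zeta_1,\dots,\zeta_k\equiv\gamma\pmod P$ be as in that lemma. Since $T>kL^2$, every subset sum of the numbers $\zeta_i-\gamma$ is a sparse multiple of $P$. Its absolute value is at most $X/R^2$.

We measure instability for the function $B$ and the interval $[1,X]$. By Step 2, every subset sum of the tuple $(QT^M(\zeta_i-\gamma))_i$ is an almost period. Constant functions have defect $0$, so by Lemma \ref{lem:def}(\textit{iii}) this tuple has instability $O(\eta^c)+o(1)$. The tuple $(QT^M\zeta_i)_i$ is separated, so it has instability $o(1)$. By Proposition \ref{prop:shift}, $Q^2T^M\gamma$ is an almost period.

Let $2^{L'-1}\le X<2^{L'}$. The number $Q^2T^M$ is a moderate power of two. So there is a small integer $a_1$ such that
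\begin{equation}\label{eq:periods}
\sum_{j\in\cJ}c_j2^j\ \text{ is an almost period, and is }o(X),
\end{equation}
whenever $\cJ\subset[a_1,L'-a_1)$ is $S$-spaced and $0\le c_j<L^2$.

\medskip\noindent\textit{Step 4: the Walsh spectrum.}
Regard $B^*=B\cdot1_{[1,X]}$ as a function on $\ZZ/2^{L'}\ZZ$, with Walsh coefficients $\widehat{B^*}(A)$. Given $\cJ$ as in \eqref{eq:periods}, let
\[
\bar B(n)=\EE B^*\Big(n+\sum_{j\in\cJ}c_j2^j\Big),
\]
where the $c_j$ are independent and uniform in $\{0,\dots,L^2-1\}$. By \eqref{eq:periods}, $\EE_n|B^*(n)-\bar B(n)|\ll\eta^c+o(1)$.

Altering the digits of $n$ at positions in $\cJ$ amounts to shifting each $c_j$ by at most $1$. This changes $\bar B(n)$ by at most $|\cJ|/L^2=o(1)$. So $B^*$ is close in mean square to a function which does not depend on these digits, and
\begin{equation}\label{eq:walsh}
\sum_{A\cap\cJ\ne\emptyset}\widehat{B^*}(A)^2\ll\eta^c+o(1).
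\end{equation}

We now choose $\cJ$ at random. Cut $[a_1,L'-a_1)$ into consecutive blocks of length $S$, discarding the remainder. Keep either the even or the odd blocks, with equal probability, and pick one uniformly random element from each block kept. If $|A|\ge a_2:=2a_1+3S$, then one of the two families of blocks contains at least $S$ elements of $A$. So $A$ meets $\cJ$ with probability at least $(1-1/e)/2$. Averaging \eqref{eq:walsh}, we get
\[
\sum_{|A|\ge a_2}\widehat{B^*}(A)^2\ll\eta^c+o(1).
\]
There are only $\exp(L^{o(1)})$ sets with $|A|<a_2$, and $L'=(1-o(1))L$. By \eqref{eq:bourgain}, these sets contribute $o(1)$ to the correlation of $B^*$ with $\mu$. By Cauchy--Schwarz and Parseval, the other sets contribute $O(\eta^{c})+o(1)$. This proves \eqref{eq:goal}.
\end{proof}

\end{document}
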